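\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\M}{\mathfrak M}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\Irr}{\operatorname{Irr}}
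\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[A reduction to finite type]{Modular decomposition numbers of symmetric groups\\ and cyclotomic Hecke algebras:\\ A reduction to finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every quiver Hecke algebra of affine type $A$, and the integral group ring of every symmetric group, is a subquotient of a quiver Hecke algebra of finite type $A$. It follows that the decomposition matrices of symmetric groups, and the adjustment matrices of cyclotomic Hecke algebras at roots of unity, all occur inside adjustment matrices for $e=\infty$. We also deduce that every coefficient of the $p$-canonical basis of an affine symmetric group, written in the Kazhdan--Lusztig basis, occurs for a finite symmetric group. These results hold for all primes $p$.
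\end{abstract}

\maketitle

\section*{Introduction}

The symmetric groups and cyclotomic Hecke algebras are governed by quiver Hecke algebras of type $A$ \cite{KL,Ro,BK1}. The quiver is a cycle of length $e$ when the Hecke parameter is an $e$th root of unity, and is a line when $e=\infty$. Over the complex numbers the decomposition numbers are known in both cases \cite{Ar,BK2}. In characteristic $p$ the remaining unknown is the \emph{adjustment matrix}, which records how the simple modules of characteristic zero decompose modulo $p$.

The case $e=\infty$ has been regarded as much the easier of the two, because its Weyl group is finite. Bowman and Cox make this expectation explicit, and propose separate conjectures for the affine and the finite case \cite{BC}. We shall prove that the finite case contains the affine one.

The result is new already for symmetric groups, so we begin with these. Write the $p$-canonical basis of a finite or affine symmetric group \cite{JW} in terms of its Kazhdan--Lusztig basis as
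\[
{}^pb_y=\sum_x {}^pa_{x,y}(t)\,b_x .
\]

\begin{thmA}[Symmetric groups]
Let $N=12n^2+19n$. There is an injection $\lambda\mapsto x(\lambda)$ from the partitions of $n$ to $\Sym_N$, and for each prime $p$ an injection $\mu\mapsto y_p(\mu)$ from the $p$-regular partitions of $n$ to $\Sym_N$, such that the decomposition numbers of $\Sym_n$ in characteristic $p$ are
\[
[S(\lambda):D(\mu)]={}^pa_{x(\lambda),\,y_p(\mu)} .
\]
\end{thmA}

The known descriptions of these numbers by $p$-Kazhdan--Lusztig polynomials \cite{RW,BCH} use an affine Weyl group, acting on an alcove geometry which changes with $p$. In Theorem A a single finite Weyl group serves for all primes. By Erdmann's theorem \cite{Er}, every composition multiplicity of a Weyl module for a general linear group is therefore also one of the coefficients ${}^pa_{x,y}$ of a finite symmetric group.

Theorem A comes from a homomorphism of algebras over $\ZZ$. Let $R_\beta(Q)$ be the quiver Hecke algebra over $\ZZ$ of a quiver $Q$ and a dimension vector $\beta$, and let $\Gamma_e$ be the cyclic quiver with $e$ vertices. A \emph{subquotient} of a graded algebra $A$ is a graded quotient of an idempotent truncation of a matrix algebra over $A$. Our main result is the following (see Theorem~\ref{main} and Corollary~\ref{cyclotomic}).

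\begin{thmB}[Reduction to finite type]
For every $e\geq2$ and every $\beta$ there are a quiver $Q$ of finite type $A$ and a dimension vector $\gamma$ such that $R_\beta(\Gamma_e)$ is a subquotient of $R_\gamma(Q)$. The same holds with $\ZZ\Sym_n$ in place of $R_\beta(\Gamma_e)$.

In particular, for each block of a cyclotomic Hecke algebra with $e<\infty$ there is a block with $e=\infty$ such that, for every $p$, the graded adjustment matrix of the former is a submatrix of that of the latter.
\end{thmB}

There is no condition on the level, the multicharge, the number of columns or the size of $p$. The same reduction holds for Hecke categories (Theorem~\ref{affine}).

\begin{thmC}
Let $J$ be a finite subset of an affine symmetric group. There is an $N$ such that, for every $p$, the matrix $({}^pa_{x,y}(t))_{x,y\in J}$ is a submatrix of $({}^pa_{x,y}(t))_{x,y\in\Sym_N}$.
\end{thmC}

Here is the idea of the proof. The geometry of a quiver of finite type $A$ can be described by commuting operators $x,y,z$ on a vector space graded by the triangular lattice. This lattice is the projection of the boundary of the octant in $\ZZ^3$. Once the tip is removed, that boundary is a cone ruled by concentric hexagons. We wrap the cyclic quiver around each hexagon, and use successive hexagons to record the successive steps of a flag. The varieties which define $R_\beta(\Gamma_e)$ then appear as the critical loci of one function on the varieties which define $R_\gamma(Q)$. Vanishing cycles give the homomorphism, and explicit correspondences show that it is surjective.

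The inclusion of the finite problem in the affine one is familiar; for algebraic groups it is due to Soergel \cite{So}. Kleshchev and Ram conjectured that adjustment matrices are trivial in finite type \cite{KR}. Williamson disproved this using the Kashiwara--Saito singularity \cite{W1}, and later showed that the primes involved grow exponentially with the rank \cite{W2}. Baumann related the Kashiwara--Saito example to the quiver with one loop \cite{Ba}, and this is the closest precursor of Theorem A known to us. The closest precursors of Theorem B are the subdivision theorems of Maksimau and Mathas--Tubbenhauer \cite{M2,MT}, which realise the algebras of $\Gamma_e$ as subquotients of those of $\Gamma_{e+1}$. Subdivision lengthens the cycle but never breaks it.

Our tools have the following sources. Vanishing cycles were applied to convolution algebras of quiver varieties by Varagnolo and Vasserot \cite{VV2}. The use of a cubic potential and a cut comes from dimensional reduction \cite{Da}, and our cut is the ``empty room'' configuration from the theory of plane partitions. Section~\ref{sec:quiver} is a graded form of the ADHM construction \cite{N1}, combined with Klyachko's description of toric sheaves by filtrations \cite{Kl}.

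Sections~\ref{sec:adj} and~\ref{sec:klr} recall adjustment matrices and the geometric construction of quiver Hecke algebras. In Section~\ref{sec:van} we construct homomorphisms between convolution algebras. Section~\ref{sec:quiver} describes the varieties of finite type in coordinates. The cone is introduced in Section~\ref{sec:cone}, and the central calculation of the critical locus is made in Section~\ref{sec:crit}. We prove the main theorem in Section~\ref{sec:main} and draw its numerical consequences in Section~\ref{sec:dec}. Section~\ref{sec:eg} works through the case of symmetric groups and completes the proof of Theorem A.

\section{Graded adjustment matrices}\label{sec:adj}

Our algebras are graded $\ZZ$-algebras whose homogeneous components are finitely generated and vanish in sufficiently negative degrees. Let $A$ be such an algebra and $\Bbbk$ a field. The graded simple $A\otimes\Bbbk$-modules are finite-dimensional. For the algebras in this paper, each of them has a unique shift whose graded dimension is invariant under $t\mapsto t^{-1}$. We let $\Irr_\Bbbk(A)$ denote the set of simple modules normalised in this way.

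\begin{defn}
For $D\in\Irr_\QQ(A)$ choose a graded $A$-stable lattice $D_\ZZ\subset D$. The {\sf adjustment matrix} of $A$ in characteristic $p$ has entries
\[
a^A_{D,E}(t)=\sum_k\,[D_\ZZ\otimes\FF_p:E\langle k\rangle]\,t^k\qquad (D\in\Irr_\QQ(A),\ E\in\Irr_{\FF_p}(A)).
\]
\end{defn}

For $\ZZ\Sym_n$, placed in degree zero, this is the usual decomposition matrix. For a cyclotomic quiver Hecke algebra of type $A$, the graded decomposition matrix in characteristic $p$ is the product of that in characteristic zero with the adjustment matrix \cite{BK2}.

\begin{defn}
A {\sf truncation} of $A$ is an algebra $\epsilon\,\mathrm{Mat}(A)\,\epsilon$, where $\mathrm{Mat}(A)$ is the endomorphism algebra of a graded free right $A$-module of finite rank and $\epsilon$ is a homogeneous idempotent. We require the associated functor on modules to take normalised simple modules to normalised simple modules or zero. A {\sf subquotient} of $A$ is a graded quotient of a truncation.
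\end{defn}

\begin{lem}\label{subquotient}
If $A'$ is a subquotient of $A$, then there are injections $\iota_\Bbbk:\Irr_\Bbbk(A')\to\Irr_\Bbbk(A)$ such that $a^{A'}_{D,E}(t)=a^A_{\iota_\QQ D,\,\iota_{\FF_p}E}(t)$ for every $p$.
\end{lem}

\begin{proof}
For a quotient we inflate modules. For a truncation, the truncation functor is exact, commutes with reduction modulo $p$, and gives a bijection from the simple modules which it does not kill to the simple modules of the truncation. We take the inverse of this bijection.
\end{proof}

\section{Quiver Hecke algebras}\label{sec:klr}

Varieties are complex, and sheaves and homology have integer coefficients unless stated otherwise. Let $G$ be a connected reductive group, and let $\pi_a:Y_a\to X$ be finitely many proper $G$-equivariant maps from smooth equidimensional varieties. Their {\sf convolution algebra} is the graded algebra
\[
\A^G(Y_\bullet/X)=\operatorname{End}^*_G\Bigl(\bigoplus_a\pi_{a*}\ZZ[\dim Y_a]\Bigr)=\bigoplus_{a,b}H^G_*(Y_a\times_XY_b),
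\]
where $H_*$ is Borel--Moore homology. Composition corresponds to convolution \cite[\S8.6]{CG}. A cohomology class on $Y_a$ defines an element supported on the diagonal.

Let $Q$ be a quiver, $\beta$ a dimension vector of height $n$, and $M$ a graded vector space of dimension $\beta$. Let $B$ be the space of representations of $Q$ on $M$, and let $G=\prod_c\GL(M_c)$. A {\sf flag type} is a sequence $\bb=(\beta_1,\beta_2,\dots)$ of dimension vectors, possibly zero, with sum $\beta$. We set
\[
Z_\bb=\{(\alpha,\ 0=M^0\subseteq M^1\subseteq\cdots\subseteq M)\mid \alpha\in B,\ \alpha M^k\subseteq M^k,\ \underline{\dim}\,M^k/M^{k-1}=\beta_k\}.
\]
This is a vector bundle over a product of partial flag varieties. So it is smooth, connected and simply connected, and it is proper over $B$.

We call $\bb$ {\sf complete} if every $\beta_k$ has height one. For complete $\bb$ and $1\leq k<n$, put
\[
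\bb^k=(\beta_1,\dots,\beta_{k-1},\ \beta_k+\beta_{k+1},\ 0,\ \beta_{k+2},\dots,\beta_n).
\]
Replacing $M^k$ by $M^{k+1}$ defines a map $Z_\bb\to Z_{\bb^k}$. The class of its graph is a {\sf merge}, and the class of the transposed graph is a {\sf split}. The classes $c_1(M^k/M^{k-1})$ on $Z_\bb$ are the {\sf dots}.

\begin{thm}[{\cite{VV1,Ro}; over $\ZZ$, \cite[\S2]{M1}}]\label{klr}
If $Q$ has no loops, then the convolution algebra of the varieties $Z_\bb$ with $\bb$ complete is the quiver Hecke algebra $R_\beta(Q)$. It is generated by the idempotents $1_\bb$, the dots and the crossings.
\end{thm}

The $k$th crossing is, up to sign, the class of the locus in $Z_\bb\times_BZ_{s_k\bb}$ where the two flags agree except possibly at step $k$. This locus is $Z_\bb\times_{Z_{\bb^k}}Z_{s_k\bb}$, and the fibre product is transversal. Indeed, if $\beta_k=\beta_{k+1}$ then both maps are $\mathbb P^1$-bundles, and otherwise they are closed embeddings defined by the vanishing of disjoint sets of arrows. Thus \emph{a crossing is a merge followed by a split}.

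We also allow the quiver $\Gamma_1$, which has one vertex and one loop.

\begin{lem}\label{loop}
For $Q=\Gamma_1$ and $\bb=(1,\dots,1)$, the convolution algebra of $Z_\bb$ is non-negatively graded and its degree zero part is $\ZZ\Sym_n$. The $k$th merge followed by the $k$th split is $1+s_k$.
\end{lem}

\begin{proof}
This is part of Springer theory. The variety $Z_\bb\times_BZ_\bb$ has $n!$ irreducible components, each of dimension $n^2=\dim Z_\bb$. Over the regular semisimple matrices they are the graphs of the elements of $\Sym_n$. Restriction to this open set is injective on top-dimensional classes, and there both claims are clear.
\end{proof}

\begin{lem}\label{truncation}
If $Q$ is of finite type $A$, then the convolution algebra of any finite family of varieties $Z_\bb$ is a truncation of $R_\beta(Q)$.
\end{lem}

\begin{proof}
Order the vertices so that every arrow points to an earlier vertex. Each representation is canonically filtered by the initial segments of this order. We may therefore refine $\bb$, without changing $Z_\bb$, until each $\beta_k$ is supported at one vertex. The variety of the complete refinement is then a bundle of flag varieties over $Z_\bb$. Its complex is a sum of shifts of the complex of $Z_\bb$, with multiplicity a product of symmetric quantum factorials.
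\end{proof}

\section{Vanishing cycles and convolution algebras}\label{sec:van}

Keep the maps $\pi_a:Y_a\to X$ of Section~\ref{sec:klr}. Let $B\subset X$ be a closed $G$-stable subvariety and let $f$ be an invariant function on $X$ which vanishes on $B$. Put $f_a=f\circ\pi_a$, and let $Z_a$ be the set of critical points of $f_a$ lying over $B$.

\begin{prop}\label{vanishing}
Suppose that each $Z_a$ is connected and simply connected, and that near $Z_a$ the critical scheme of $f_a$ is smooth and equal to $Z_a$. Let $r_a$ be the codimension of $Z_a$ in $Y_a$. There is a homomorphism of graded algebras
\[
\Psi:\A^G(Y_\bullet/X)\longrightarrow\A^G(Z_\bullet/B)
\]
with the following properties.
\begin{itemize}[leftmargin=2.2em]
\item[$(i)$] It sends a cohomology class on $Y_a$ to its restriction to $Z_a$.
\item[$(ii)$] Let $C\subset Y_a\times_XY_b$ be smooth, closed, equidimensional and $G$-stable. Suppose that the scheme $C_0=C\cap(Z_a\times Z_b)$ is smooth and connected, and that $2(\dim C-\dim C_0)=r_a+r_b$. Then $\Psi[C]=\pm[C_0]$.
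\end{itemize}
\end{prop}

\begin{proof}
We may replace $G$ by a maximal compact subgroup. Consider the vanishing cycle functor
\[
\Phi(\mathcal F)=\bigl(R\Gamma_{\{\re f\geq0\}}\mathcal F\bigr)\big|_B .
\]
It commutes with proper direct images. By hypothesis, the Hessian of $f_a$ is non-degenerate on the normal bundle of $Z_a$. By the Morse--Bott lemma, the corresponding functor on $Y_a$ therefore takes $\ZZ_{Y_a}$ to a rank one local system on $Z_a$ placed in degree $r_a$. This local system is trivial, so
\[
\Phi(\pi_{a*}\ZZ_{Y_a}[\dim Y_a])\cong\pi_{a*}\ZZ_{Z_a}[\dim Z_a].
\]
Applying $\Phi$ to morphisms defines $\Psi$, and $(i)$ is immediate.

We now describe $\Psi$ on cycles. Using an invariant metric, split the normal bundle of $Z_a$ into the positive and negative subbundles for the Hessian of $\re f_a$. These are orientable real bundles of rank $r_a$. Exponentiating small disc bundles gives invariant submanifolds $\Delta_a^\pm\supset Z_a$ such that $\pm\re f_a>0$ on $\Delta_a^\pm\setminus Z_a$. The images of their boundaries are closed in $X$ and disjoint from $B$. After removing these images from $X$, we may assume that the $\Delta_a^\pm$ are closed submanifolds of $Y_a$.

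Consider the Gysin and restriction maps
\[
\ZZ_{\Delta_a^+}[-r_a]\longrightarrow\ZZ_{Y_a}\longrightarrow\ZZ_{\Delta_a^-}.
\]
The vanishing cycles of all three terms are $\ZZ_{Z_a}[-r_a]$. Since $\Delta_a^+$ and $\Delta_a^-$ meet transversally in $Z_a$, the composite induces the Thom isomorphism. Hence both maps induce isomorphisms. To compute $\Psi(c)$ for $c\in H^G_*(Y_a\times_XY_b)$, we may therefore first compose $c$ with the Gysin map of $\Delta_a^+$ and the restriction map of $\Delta_b^-$. The result is the intersection with supports
\[
c\cap[\Delta_a^+\times\Delta_b^-]\in H_*^G(\Delta_a^+\times_X\Delta_b^-).
\]
The signs of $\re f$ show that $\Delta_a^+\times_X\Delta_b^-=Z_a\times_BZ_b$. The morphism defined by this class thus factors through the restriction from $\Delta_a^+$ to $Z_a$ and the Gysin map from $Z_b$ to $\Delta_b^-$. The functor $\Phi$ takes these two maps to the identifications made above. So, up to sign, $\Psi(c)$ is the displayed class.

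For $(ii)$, the intersection of $C$ with $\Delta_a^+\times\Delta_b^-$ is $C_0$ as a set. We show that it is transversal. The function $f_a-f_b$ vanishes on $C$, so at a point of $C_0$ its Hessian vanishes on $TC$. On $T(\Delta_a^+\times\Delta_b^-)$ the real part of this Hessian is positive semi-definite, with kernel $T(Z_a\times Z_b)$. Hence
\[
TC\cap T(\Delta_a^+\times\Delta_b^-)=TC\cap T(Z_a\times Z_b)=TC_0 .
\]
This has real codimension $r_a+r_b$ in $TC$, which is the real codimension of $\Delta_a^+\times\Delta_b^-$ in $Y_a\times Y_b$. The result follows.
\end{proof}

\section{Graded quiver varieties and pairs of flags}\label{sec:quiver}

We now work with finite-dimensional $\ZZ^2$-graded vector spaces. Put
\[
\eps_x=(1,0),\qquad\eps_y=(0,1),\qquad\eps_z=(-1,-1),
\]
and for graded spaces $U,V$ put
\[
(U,V)_\eps=\sum_{d\in\ZZ^2}\dim U_d\,\dim V_{d+\eps},\qquad\langle U,V\rangle=(U,V)_{\eps_x}+(U,V)_{\eps_y}+(U,V)_{\eps_z}.
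\]
Fix a graded space $W$.

\begin{defn}
A {\sf datum} on $V$ consists of maps $x,y:V\to V$, $i:W\to V$ and $j:V\to W$, of degrees $\eps_x$, $\eps_y$, $0$ and $(1,1)$ respectively, such that
\[
xy-yx=ij
\]
and such that $i(W)$ generates $V$ under $x$ and $y$. The group of graded automorphisms of $V$ acts freely on data, and we let $\M(V)$ be the quotient. This is a graded quiver variety in the sense of \cite{N2}.
\end{defn}

Let $S$ be the space of endomorphisms of $W$ which strictly raise both coordinates of the degree. We define
\[
\pi:\M(V)\to S,\qquad(x,y,i,j)\mapsto\sum_{a,b\geq0}j\,y^bx^a\,i .
\]

\subsection{Pairs of flags}
Order $\ZZ^2$ coordinatewise, and let $\pr_d$ be the projection of $W$ onto $W_{\leq d}=\bigoplus_{d'\leq d}W_{d'}$. To $s\in S$ we attach the element $g=1-s$ and the two flags
\[
F_a=W_{\leq(a,\infty)},\qquad F'_b=g\,W_{\leq(\infty,b)} .
\]

\begin{prop}\label{flags}
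The variety $\M(V)$ is isomorphic over $S$ to the variety of pairs $(s,K)$, where $K$ is a family of subspaces $K_{(a,b)}\subseteq F_a\cap F'_b$, increasing in $a$ and $b$, with $\dim K_d=\dim W_{\leq d}-\dim V_d$. Under this isomorphism $V_d=W_{\leq d}/\pr_d(K_d)$. In particular $\pi$ is proper. Moreover $j=0$ on $\pi^{-1}(0)$.
\end{prop}

\begin{proof}
We first attach to $s$ an infinite-dimensional datum on $\widehat V=\bigoplus_dW_{\leq d}$. Since $g$ preserves $\ker\pr_d$, it induces an automorphism $g_d$ of $W_{\leq d}$. Let $\hat\imath$ be the inclusion $W_d\subseteq W_{\leq d}$, and for $w\in W_{\leq d}$ put
\[
\hat x(w)=w,\qquad\hat y(g_dw)=g_{d+\eps_y}w,\qquad\hat\jmath(g_dw)=(sw)_{d+(1,1)} .
\]
To check the relation, let $d=(a,b)$ and $u=g_dw$. Write $\hat xu=g_{d+\eps_x}(w+w')$, where all components of $w'$ have first coordinate $a+1$. Then
\[
\hat x\hat yu=\pr_{d+\eps_y}(gw),\qquad\hat y\hat xu=\pr_{d+(1,1)}g(w+w').
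\]
These agree in all degrees with first coordinate at most $a$, and both vanish in the degrees $(a+1,b')$ with $b'\leq b$. In degree $(a+1,b+1)$ their difference is $(sw)_{d+(1,1)}$, as required. For homogeneous $w\in W$, the element $\hat x^a\hat y^b\hat\imath(w)$ equals $w$, and $\hat y^b\hat x^a\hat\imath(w)$ equals $g_dw$, where $d$ is the degree of these elements. Hence $\widehat V$ is generated by $W$, and $\pi(\widehat V)=s$.

Now take any datum on $V$ with image $s$, and put
\[
\rho=(1-x)^{-1}(1-y)^{-1}i,\qquad\rho'=(1-y)^{-1}(1-x)^{-1}i .
\]
The relation $xy-yx=ij$ gives $\rho-\rho'=\rho j\rho'=\rho s$, so $\rho'=\rho g$. Define $\widehat V\to V$ by sending $w\in W_{\leq d}$ to $(\rho w)_d$. This map commutes with $x$ and $i$. It sends $g_dw$ to $(\rho'w)_d$, so it also commutes with $y$ and $j$. It is surjective because $W$ generates $V$. Thus $\M(V)$ parametrises pairs $(s,\widehat K)$, where $\widehat K\subseteq\widehat V$ is a graded subspace of the right codimension which is stable under $\hat x,\hat y$ and killed by $\hat\jmath$. If $s=0$ then $\hat\jmath=0$, which proves the last assertion.

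It remains to compare $\widehat K$ with $K$. For $d=(a,b)$ the map $\pr_d$ is injective on $F_a\cap F'_b$, and for $v\in F_a\cap F'_b$ we have
\[
\hat x\pr_dv=\pr_{d+\eps_x}v,\qquad\hat y\pr_dv=\pr_{d+\eps_y}v .
\]
So a family $K$ gives a subspace $\widehat K_d=\pr_dK_d$ which is stable under $\hat x$ and $\hat y$. These operators commute on it, so it is killed by $\hat\jmath$. Conversely, given $\widehat K$ and $u\in\widehat K_d$, the element $v=\hat x^k\hat y^ku=\hat y^k\hat x^ku\in W$ is independent of $k\gg0$. The first expression shows that $v\in F_a$ and $\pr_dv=u$, and the second shows that $v\in F'_b$. These constructions are mutually inverse, and all of them work in families.
\end{proof}

Choose $l$ so that $W$, and the finitely many spaces $V$ under consideration, are supported in the open square $(-l,l)^2$. The diagram
\[
F_{-l}\to\cdots\to F_{l-1}\to W\leftarrow F'_{l-1}\leftarrow\cdots\leftarrow F'_{-l}
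\]
is a representation of a quiver $Q$ of finite type $A$. Let $\gamma$ be its dimension vector, and let $\mathbf B$ and $\mathbf G$ be the corresponding space of representations and group. Identifying $F'_b$ with $W_{\leq(\infty,b)}$ by means of $g$, we obtain a map $S\to\mathbf B$.

\begin{cor}\label{slice}
For each $V$ there is a flag type for $(Q,\gamma)$ whose variety $\mathbf Y(V)$ satisfies $\M(V)=\mathbf Y(V)\times_{\mathbf B}S$. The action map $\mathbf G\times S\to\mathbf B$ is smooth.
\end{cor}

\begin{proof}
A family $K$ is the same as a flag of subrepresentations whose $b$th step is $K_{(a,b)}$ at the vertex $F_a$, is $F'_b$ at the vertex $W$, and is $F'_{\min(b,b')}$ at the vertex $F'_{b'}$. The subspaces at the last two kinds of vertex are forced by their dimensions.

For the second claim we must show that $\GL(W)\times S\to\Fl\times\Fl'$ is smooth, where $\Fl$ and $\Fl'$ are the partial flag varieties containing $F$ and $F'$. At $s=0$, the tangent space to $\Fl'$ consists of the endomorphisms of $W$ which strictly raise the second coordinate. Those which also strictly raise the first coordinate come from $S$, and the others come from the stabiliser of $F$. So the map is smooth at $s=0$. A one-parameter group of graded automorphisms of $W$ contracts $S$ to $0$, so the map is smooth everywhere.
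\end{proof}

\subsection{Nested data}
Let $V'=V\oplus T$. Let $C(V',V)\subset\M(V')\times_S\M(V)$ be the closed subscheme on which $K'\subseteq K$. It parametrises a datum on $V'$ together with a quotient datum of the dimension of $V$.

\begin{lem}\label{nested}
The variety $\M(V)$ is smooth and equidimensional. If the support of $T$ contains no subset $\{d,\,d+\eps,\,d+(1,1)\}$ with $\eps\in\{\eps_x,\eps_y\}$, then so is $C=C(V',V)$, and
\[
2\dim C-\dim\M(V')-\dim\M(V)=\langle V',T\rangle-\langle T,V\rangle-(T,T)_0+(W,T)_0-(W,T)_{\eps_z}.
\]
\end{lem}

\begin{proof}
Consider the quadruples $(x,y,i,j)$ on $V'$ for which $T$ is stable under $x,y$ and killed by $j$. By hypothesis $xy$ and $yx$ vanish on $T$, so $\mu=xy-yx-ij$ is a map from $V=V'/T$ to $V'$. The scheme $C$ is the quotient of the locus where $\mu=0$ and $W$ generates by the free action of the stabiliser of $T$.

We claim that $d\mu$ is surjective on this locus. A linear form vanishing on its image is given by a map $z:V'\to V$ of degree $\eps_z$. Varying $j$ gives $zi=0$. Varying $x$ and $y$ by maps $V\to V'$ shows that $z$ commutes with $y$ and $x$. Since $W$ generates, $z=0$. This proves smoothness, and the case $T=0$ treats $\M(V)$. Counting variables, equations and symmetries gives
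\begin{align*}
\dim C-\dim\M(V)&=(V',T)_{\eps_x}+(V',T)_{\eps_y}+(W,T)_0-(T,V)_{\eps_z}-(V',T)_0,\\
\dim\M(V')-\dim C&=(T,V)_{\eps_x}+(T,V)_{\eps_y}+(W,T)_{\eps_z}-(V',T)_{\eps_z}-(T,V)_0 .
\end{align*}
Subtracting the second line from the first gives the formula.
\end{proof}

\section{The cyclic quiver on a cone}\label{sec:cone}

For the rest of the paper we fix $e\geq1$, put $I=\ZZ/e\ZZ$, and use the notation $\beta,n,M,B,G,Z_\bb$ for the quiver $\Gamma_e$. A point $\alpha\in B$ consists of maps $\alpha_c:M_{c-1}\to M_c$ for $c\in I$.

\subsection{The geometry}
We make $\ZZ^2$ into a quiver, with arrows $x$, $y$ and $z$ from each $d$ to $d+\eps_x$, $d+\eps_y$ and $d+\eps_z$. We identify $\ZZ^2$ with the cone
\[
\Sigma=\{(u,v,w)\in\ZZ_{\geq0}^3\mid uvw=0\}
\]
by the bijection $(u,v,w)\mapsto(u-w,v-w)$. Each arrow then adds a standard basis vector, followed if necessary by subtracting $(1,1,1)$. We say that the arrow is {\sf cut} if this subtraction is necessary.

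\begin{defn}
For $d=(u,v,w)\in\Sigma$ we set
\[
\|d\|=\max(u,\ v-e+1,\ w),\qquad
\res(d)=\begin{cases}v&\text{if }u\geq1,\ 0<v<e,\ w=0,\\0&\text{otherwise,}\end{cases}
\]
where the {\sf residue} $\res(d)$ is read in $I$. The $k$th {\sf lane} $\Lambda_k$ is the full subquiver on the vertices with $\|d\|=k$. The arrows $y:(u,v-1,0)\to(u,v,0)$ with $u\geq1$ and $1\leq v\leq e$ are {\sf special}.
\end{defn}

The following facts are immediate from the definitions. Cut arrows lower $\|d\|$ by one, and the other arrows preserve it or raise it by one. We have $\Lambda_0=\{(0,v,0)\mid0\leq v<e\}$. For $k\geq1$ and $k'=k+e-1$, the lane $\Lambda_k$ is the hexagon
\begin{equation}\label{hexagon}
(k,0,0)\xrightarrow{y^{k'}}(k,k',0)\xleftarrow{x^k}(0,k',0)\xrightarrow{z^k}(0,k',k)\xleftarrow{y^{k'}}(0,0,k)\xrightarrow{x^k}(k,0,k)\xleftarrow{z^k}(k,0,0).
\end{equation}
Its first $e$ arrows are special. The remaining arrows form a path through all its vertices of residue $0$.

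\subsection{Flags as quotient modules}
\begin{defn}
For $\alpha\in B$ we define a $\ZZ^2$-graded $\CC[x,y,z]$-module $\Omega(\alpha)$. It vanishes on $\Lambda_0$ and is $M_{\res(d)}$ in every other degree $d$. A special arrow with target $(u,v,0)$ acts by $\alpha_v$, and a cut arrow acts by zero. Every other arrow with source outside $\Lambda_0$ acts by the identity.
\end{defn}

The operators commute, because the two paths round each unit square of $\Sigma$ act in the same way and every path which leaves $\Sigma$ acts by zero.

\begin{lem}\label{universal}
The module $\Omega(\alpha)$ is generated by its components on $\Lambda_1$. If $V$ is a graded $\CC[x,y,z]$-module which vanishes on $\Lambda_0$, then every homomorphism of $\Lambda_1$-representations $\Omega(\alpha)|_{\Lambda_1}\to V|_{\Lambda_1}$ extends to a homomorphism $\Omega(\alpha)\to V$.
\end{lem}

\begin{proof}
For $d\in\Sigma\setminus\Lambda_0$ let $\bar d$ be the coordinatewise minimum of $d$ and $(1,e,1)$. Then $\bar d\in\Lambda_1$, and the monomial $m_d$ with exponent $d-\bar d$ acts as the identity from $\Omega(\alpha)_{\bar d}$ to $\Omega(\alpha)_d$. This proves the first claim.

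Given a homomorphism $\varphi$ on $\Lambda_1$, put $\varphi_d=m_d\varphi_{\bar d}$. Let $d\to d'$ be an arrow which is not cut. Either $\bar d'=\bar d$ and the arrow acts by the identity on $\Omega(\alpha)$, or $m_{d'}=m_d$ and $\bar d\to\bar d'$ is an arrow of $\Lambda_1$ with the same letter and the same action. In both cases $\varphi$ commutes with the arrow. If an arrow is cut at $d$, then the arrow with the same letter is cut at $\bar d$ and has its target in $\Lambda_0$. It therefore kills $\varphi_{\bar d}$, and hence also $\varphi_d$.
\end{proof}

For a dimension vector $\delta$ of $\Gamma_e$ and $k\geq1$, let $\delta^{(k)}$ be a graded space supported on $\Lambda_k$ with dimension $\delta_{\res(d)}$ in degree $d$. To a flag type $\bb=(\beta_1,\dots,\beta_n)$ we attach
\[
V(\bb)=\bigoplus_{k=1}^n(\beta_k+\dots+\beta_n)^{(k)} .
\]

\begin{lem}\label{quot}
The graded quotient modules of $\Omega(\alpha)$ with the dimension of $V(\bb)$ correspond to the points $(\alpha,M^\bullet)\in Z_\bb$. The quotient is $(M/M^{k-1})_{\res(d)}$ in a degree $d\in\Lambda_k$ with $1\leq k\leq n$.
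\end{lem}

\begin{proof}
The vertices of $\Lambda_k$ of residue $c$ are joined by arrows which act as the identity, and the kernel has the same dimension at each of them. So it is the same subspace $M^{k-1}_c$ at each of them. The special arrows show that $M^{k-1}$ is a subrepresentation. The arrows $(k,c,0)\to(k+1,c,0)$ for $0\leq c<e$ show that $M^{k-1}\subseteq M^k$. Conversely a flag defines a submodule, because the only arrows which lower $\|d\|$ act by zero.
\end{proof}

\subsection{The Euler form}
Let $\chi(\delta,\tau)=\sum_c\delta_c\tau_c-\sum_c\delta_{c-1}\tau_c$ be the Euler form of $\Gamma_e$.

\begin{lem}\label{euler}
For $k\geq1$ we have
\[
\langle\delta^{(k)},\tau^{(k)}\rangle-(\delta^{(k)},\tau^{(k)})_0=-\chi(\delta,\tau),\qquad
\langle\delta^{(k)},\tau^{(k+1)}\rangle-\langle\tau^{(k+1)},\delta^{(k)}\rangle=\chi(\delta,\tau).
\]
\end{lem}

\begin{proof}
Removing the special arrows from $\Lambda_k$ leaves one path for each residue, and a path has one more vertex than it has arrows. This gives the first formula.

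Every vertex has three incoming and three outgoing arrows, and the set $\{d\mid\|d\|\leq k\}$ is finite. So there are as many outward arrows, from $\Lambda_k$ to $\Lambda_{k+1}$, as inward arrows. The $e$ inward arrows $z:(k+1,v,0)\to(k,v-1,0)$ with $1\leq v\leq e$ contribute $-\sum_c\delta_{c-1}\tau_c$. The $e-1$ outward arrows $x:(k,c,0)\to(k+1,c,0)$ with $0<c<e$ contribute $\sum_{c\neq0}\delta_c\tau_c$. All other arrows between the two lanes have both ends of residue $0$. Among these the outward arrows outnumber the inward arrows by one, so they contribute $\delta_0\tau_0$.
\end{proof}

\section{The critical locus}\label{sec:crit}

We now choose $W$, and a function on $S\times B$, so that the equations for a critical point present the module $\Omega(\alpha)$. Choose $m\geq1$ such that $\|d+(m+1)\eps_z\|>n$ for every $d\in\Lambda_1$, and $\|d'-m\eps_z\|>n$ for every target $d'$ of an arrow of $\Lambda_1$.

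\begin{defn}\label{framing}
Let $W$ be the direct sum of the following $G$-modules.
\begin{itemize}[leftmargin=2em]
\item For each vertex $d\in\Lambda_1$ and $0\leq k\leq m$, a copy $W^{d,k}$ of $M_{\res(d)}$ in degree $d+k\eps_z$.
\item For each arrow $h:d\to d'$ of $\Lambda_1$ and $1\leq k\leq m$, a copy $W^{h,k}$ of $M_{\res(d)}$ in degree $d'-k\eps_z$.
\item For each $c\in I$, a copy $W^c$ of $M_c$ in a degree $d_c$. We choose the $d_c$ far from one another, from the degrees above and from $\Lambda_0,\dots,\Lambda_n$.
\end{itemize}
\end{defn}

We label the components of $i$ and $j$ by the same superscripts. Let $\Omega_h(\alpha)$ be the action of an arrow $h$ on $\Omega(\alpha)$. For a datum on $V$ and $\alpha\in B$, define a map $\theta:W\to V$ of degree $\eps_z$ by
\begin{gather*}
\theta^{d,k}=i^{d,k+1}\quad(k<m),\qquad\theta^{d,m}=0,\qquad\theta^c=0,\\
\theta^{h,k}=i^{h,k-1}\quad(k>1),\qquad\theta^{h,1}=h\cdot i^{d,0}-i^{d',0}\,\Omega_h(\alpha).
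\end{gather*}
Here $h\cdot i^{d,0}$ means $xi^{d,0}$, $yi^{d,0}$ or $i^{d,1}$ according as $h$ has the letter $x$, $y$ or $z$. We set
\[
f=\tr(j\theta).
\]
This involves only $\alpha$ and the maps $ji$, $jxi$ and $jyi$, which are homogeneous components of $s$. So $f$ is a $G$-invariant function on $X=S\times B$ which does not depend on $V$. It vanishes on $B=\{0\}\times B$.

\begin{thm}\label{critical}
Let $\bb$ be a flag type with $n$ steps, and put $Y_\bb=\M(V(\bb))\times B$. The critical points of $f$ on $Y_\bb$ which lie over $B$ form a smooth open subscheme of the critical scheme. It is $G$-equivariantly isomorphic to $Z_\bb$ over $B$.
\end{thm}

\begin{proof}
Put $V=V(\bb)$. By the proof of Lemma~\ref{nested}, the equation $xy-yx=ij$ is transversal. We introduce a Lagrange multiplier $z:V\to V$ of degree $\eps_z$. Before taking the quotient by automorphisms of $V$, the critical scheme of $f$ is then isomorphic to that of
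\[
L=\tr\bigl(z(xy-yx-ij)\bigr)+f=\tr\bigl(z(xy-yx)\bigr)+\tr\bigl(j(\theta-zi)\bigr).
\]
The variables $x,y,z,i,j,\alpha$ are now subject only to the open condition that $W$ generates $V$ under $x$ and $y$.

\smallskip
\emph{Step 1: the points.}
Over $B$ we have $j=0$, by Proposition~\ref{flags}. The equations $dL=0$ then say that $x,y,z$ commute and that $zi=\theta$. By the choice of $m$ and $d_c$ we have $i^{h,m}=0$ and $i^c=0$. So $zi=\theta$ is equivalent to
\[
i^{h,k}=0,\qquad i^{d,k}=z^ki^{d,0},\qquad h\,i^{d,0}=i^{d',0}\,\Omega_h(\alpha),
\]
where $h$ now acts on $V$ by its letter. The last equations say that the $i^{d,0}$ form a homomorphism of $\Lambda_1$-representations. By Lemma~\ref{universal} this extends uniquely to $\Omega(\alpha)\to V$, and the generating condition says that the extension is surjective. Conversely, every such surjection gives a solution. By Lemma~\ref{quot} we obtain a bijective equivariant morphism from $Z_\bb$ to the set of critical points over $B$. At these points all cut arrows vanish and the maps $i^{d,0}$ are isomorphisms.

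\smallskip
\emph{Step 2: a normal form.}
We replace the variables $i^{d,k+1}$ and $i^{h,k-1}$ by
\[
\zeta^{d,k}=i^{d,k+1}-zi^{d,k}\quad(0\leq k<m),\qquad\zeta^{h,k}=i^{h,k-1}-zi^{h,k}\quad(1<k\leq m).
\]
This is a triangular change of coordinates. Since $i^{h,m}=0$, the map $\theta^{h,1}-zi^{h,1}$ differs from
\[
\sigma_h=h\,i^{d,0}-i^{d',0}\,\Omega_h(\alpha)
\]
by a sum of terms $\pm z^a\zeta$. We absorb these terms by adding multiples of $j^{h,1}z^a$ to the components of $j$ which are paired with the $\zeta$. Call the new components $j'$. The components $j^{d,m}$ and $j^c$ vanish for degree reasons.

The term $\tr(z(xy-yx))$ is a signed sum over the oriented triangles of $\ZZ^2$. Lifting a triangle to $\ZZ^3$ raises the least coordinate by exactly one, so each triangle contains exactly one cut arrow. The two triangles containing a given cut arrow are completed by the two paths round a unit square $\square$ of $\Sigma$. Let $\sigma_\square$ be the difference of these paths, with the appropriate sign. We obtain
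\[
L=\tr(j'\zeta)+\xi\cdot\sigma(\eta).
\]
Here $\xi$ consists of the cut arrows and the $j^{h,1}$. The variable $\eta$ consists of the other arrows, the $i^{d,0}$ and $\alpha$. Finally $\sigma=(\sigma_\square,\sigma_h)$, and the dot is the trace pairing.

\smallskip
\emph{Step 3: transversality.}
We claim that $d\sigma$ is surjective at the points of Step 1. We assign a variable to each component of $\sigma$, so that the resulting block matrix is triangular with surjective diagonal blocks.

Consider a square with least vertex $d$. If $d\in\Lambda_0$ then $\sigma_\square$ takes values in the zero space, so suppose that $d\notin\Lambda_0$. We assign to it the arrow $y$, $z$ or $x$ leaving $d$, according as the square lies in the face $w=0$, $u=0$ or $v=0$. In $\sigma_\square$ this arrow is followed by $x$, $y$ or $z$ respectively. The latter arrow acts by the identity on $\Omega(\alpha)$, so it is surjective on $V$. Hence the diagonal block is surjective.

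List the squares by decreasing sum of the coordinates of $d$. If $d$ lies on an axis then it is the least vertex of two squares, and we list first the one whose assigned arrow runs along the axis. With this order, no assigned arrow occurs in an earlier square.

We list the $\sigma_h$ last, and assign to them variables which occur in no square. The arrows of $\Lambda_1$ which are not special form a path. We traverse it, and assign to each arrow the variable $i^{d,0}$ at its newly reached end. These arrows act invertibly on $V$, so the blocks are surjective. Finally, to the special arrow with target $(1,v,0)$ we assign $\alpha_v$. This block is surjective because $i^{d',0}$ is invertible. The claim follows.

\smallskip
The critical scheme of $L$ is defined by $\zeta=0$, $j'=0$, $\sigma=0$ and $\xi\circ d\sigma=0$. Near our points the last equation is equivalent to $\xi=0$, and $\sigma=0$ is smooth. So the critical scheme is smooth there, and $j$ vanishes on it. In particular, all nearby critical points lie over $B$. The morphism of Step 1 is now a bijection from an irreducible variety to a smooth one, and is therefore an isomorphism.
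\end{proof}

\section{The reduction to finite type}\label{sec:main}

From now on we consider the complete flag types $\bb$ together with the types $\bb^k$. By Theorem~\ref{critical}, Proposition~\ref{vanishing} provides a homomorphism
\[
\Psi:\A^G(Y_\bullet/X)\to\A^G(Z_\bullet/B).
\]

\begin{prop}\label{merge}
Let $\bb$ be complete, let $1\leq k<n$, and put $C=C(V(\bb),V(\bb^k))$. Then $\Psi$ sends the class of $C\times B$ and its transpose to the $k$th merge and split, up to sign.
\end{prop}

\begin{proof}
We check the hypotheses of Proposition~\ref{vanishing}$(ii)$. Put $V'=V(\bb)$, $V=V(\bb^k)$ and $\tau=\beta_{k+1}$. Then $V'=V\oplus T$ with $T=\tau^{(k+1)}$. By \eqref{hexagon}, a lane contains no two composable arrows with different letters. So $C$ is smooth, by Lemma~\ref{nested}.

A pair in $Z_\bb\times Z_{\bb^k}$ lies in $C\times B$ precisely when the two representations $\alpha$ agree and the second quotient of $\Omega(\alpha)$ is a quotient of the first. By Lemma~\ref{quot}, this says that each step of the first flag is contained in the corresponding step of the second. Steps of equal dimension must then agree. This argument applies to points with values in any $\CC$-algebra. So the scheme-theoretic intersection is the graph of $Z_\bb\to Z_{\bb^k}$, which is smooth and connected.

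Since $\dim Z_\bb-\dim Z_{\bb^k}=\chi(\beta_k,\tau)$, the condition on dimensions reads
\begin{equation}\label{half}
2\dim C-\dim\M(V')-\dim\M(V)=\chi(\beta_k,\tau).
\end{equation}
We compute the left-hand side by Lemma~\ref{nested}. The term $(W,T)_0-(W,T)_{\eps_z}$ telescopes along each string of summands in Definition~\ref{framing}. What remains involves $T$ only on $\Lambda_1$ and beyond $\Lambda_n$, so it is zero. The other terms are
\[
\bigl(\langle V,T\rangle-\langle T,V\rangle\bigr)+\bigl(\langle T,T\rangle-(T,T)_0\bigr).
\]
Put $\delta=\beta_{k+2}+\dots+\beta_n$. The space $V$ has dimension vectors $\delta+\beta_k+\tau$, $\delta$ and $\delta$ on $\Lambda_k$, $\Lambda_{k+1}$ and $\Lambda_{k+2}$ respectively. No other lane is adjacent to $\Lambda_{k+1}$. By Lemma~\ref{euler}, the expression above equals
\[
\chi(\delta+\beta_k+\tau,\tau)+\bigl(\chi(\tau,\delta)-\chi(\delta,\tau)\bigr)-\chi(\tau,\delta)-\chi(\tau,\tau)=\chi(\beta_k,\tau).
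\]
This proves \eqref{half}.
\end{proof}

\begin{thm}\label{main}
Let $(Q,\gamma)$ be the quiver of finite type $A$ and the dimension vector attached in Section~\ref{sec:quiver} to the space $W$ of Definition~\ref{framing}. If $e\geq2$, then $R_\beta(\Gamma_e)$ is a subquotient of $R_\gamma(Q)$. If $e=1$, then $\ZZ\Sym_n$ is a subquotient of $R_\gamma(Q)$.
\end{thm}

\begin{proof}
Put $\mathbf Y_\bb=\mathbf Y(V(\bb))$. The map $X\to S\to\mathbf B$ is equivariant along the natural homomorphism $G\to\mathbf G$. By Corollary~\ref{slice} and base change, pulling back sheaves gives the first of the graded homomorphisms
\begin{equation}\label{composite}
\A^{\mathbf G}(\mathbf Y_\bullet/\mathbf B)\longrightarrow\A^G(Y_\bullet/X)\xrightarrow{\ \Psi\ }\A^G(Z_\bullet/B).
\end{equation}
We show that the image of the composite contains the merges, splits and dots.

Over the open image of $\mathbf G\times S$ in $\mathbf B$, consider the subscheme of $\mathbf Y_\bb\times_{\mathbf B}\mathbf Y_{\bb^k}$ on which the flags are nested. Its preimage under the smooth map of Corollary~\ref{slice} is $\mathbf G\times C$, with $C$ as in Proposition~\ref{merge}. So the class of its closure pulls back to $[C\times B]$. By Proposition~\ref{merge}, the merges and splits are in the image.

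The bundles $K_d$ are restrictions of tautological bundles on $\mathbf Y_\bb$. By Propositions~\ref{vanishing}$(i)$ and~\ref{flags}, the image therefore contains the classes
\[
\kappa_d=c_1(W_{\leq d})-c_1(V_d)\in H^2_G(Z_\bb).
\]
Near $d_c$ the space $V$ vanishes, so for $d=d_c$ we have
\[
\kappa_d-\kappa_{d-\eps_x}-\kappa_{d-\eps_y}+\kappa_{d-(1,1)}=c_1(M_c).
\]
Hence the image contains every $c_1(W_{\leq d})$, and so every $c_1(V_d)$. By Lemma~\ref{quot} these are the classes $c_1(M_c/M^{k-1}_c)$, and their differences are the dots.

Now truncate \eqref{composite} to the complete flag types. The source is a truncation of $R_\gamma(Q)$, by Lemma~\ref{truncation}. The image contains the idempotents, the dots, and each merge followed by a split. If $e\geq2$, these generate $R_\beta(\Gamma_e)$ by Theorem~\ref{klr}. If $e=1$, we compose with the projection to degree zero. By Lemma~\ref{loop} the image then contains $1$ and every $1+s_k$, and so equals $\ZZ\Sym_n$.
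\end{proof}

\section{Decomposition numbers and $p$-canonical bases}\label{sec:dec}

\subsection{Cyclotomic Hecke algebras}
For a multicharge $\kappa$, let $H^\beta(\kappa)$ be the corresponding cyclotomic quotient of the quiver Hecke algebra, as in \cite[\S2]{BC}. After extension of scalars, these algebras are the blocks of cyclotomic Hecke algebras \cite{BK1}. The next result completes the proof of Theorem B.

\begin{cor}\label{cyclotomic}
Given $e\geq2$ and $\beta$, there is an algebra $H^\gamma(\kappa')$ with $e=\infty$ whose graded adjustment matrix contains that of $H^\beta(\kappa)$ as a submatrix, for all $\kappa$ and all $p$. Likewise, there is such an algebra whose adjustment matrix contains the decomposition matrix of $\Sym_n$ for all $p$.
\end{cor}

\begin{proof}
Take $(Q,\gamma)$ from Theorem~\ref{main}. Let $\kappa'$ contain each vertex of $Q$ with multiplicity equal to the height of $\gamma$. Over any field, every graded simple $R_\gamma(Q)$-module factors through $H^\gamma(\kappa')$ \cite[\S2]{LV}. So these two algebras have the same adjustment matrix, and Lemma~\ref{subquotient} applies.
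\end{proof}

\subsection{Finite symmetric groups}
We recall some facts from \cite[\S4.1]{JMW} and \cite{JW}. The direct image of the constant sheaf on a generalised Bott--Samelson variety is a parity complex, over any field. It is a sum of shifts of parity sheaves $\mathcal E_y$. We label these by longest coset representatives when the flags are partial. Over $\QQ$ they are intersection cohomology complexes. Each $\mathcal E_y(\FF_p)$ lifts to an indecomposable $\mathcal E_y(\ZZ_p)$, and ${}^pa_{x,y}(t)$ is the graded multiplicity of $\mathcal E_x(\QQ_p)$ in $\mathcal E_y(\ZZ_p)\otimes\QQ_p$. The following consequence is a standard form of Brauer reciprocity; compare \cite{W1}.

\begin{lem}\label{brauer}
Let $\A$ be the convolution algebra, equivariant or not, of finitely many generalised Bott--Samelson varieties over a finite or affine partial flag variety. Its adjustment matrix is $({}^pa_{x,y}(t))$, where $x$ and $y$ run over the labels of the summands over $\QQ$ and over $\FF_p$ respectively.
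\end{lem}

\begin{proof}
By parity vanishing, $\A$ is free over $\ZZ$ and its formation commutes with change of coefficients. The graded simple modules over a field are the multiplicity spaces of the indecomposable summands. Take a primitive idempotent over $\FF_p$ which cuts out a shift of $\mathcal E_y$, and lift it to $\ZZ_p$. Up to that shift, its graded rank on the simple module labelled by $x$ is the adjustment number. This rank is also the graded multiplicity of $\mathcal E_x(\QQ_p)$ in $\mathcal E_y(\ZZ_p)\otimes\QQ_p$.
\end{proof}

\begin{thm}\label{finite}
Let $N=\dim W$. The adjustment matrix of $R_\beta(\Gamma_e)$ for $e\geq2$, and the decomposition matrix of $\Sym_n$ for $e=1$, are submatrices of $({}^pa_{x,y}(t))_{x,y\in\Sym_N}$. The labelling of the rows is independent of $p$.
\end{thm}

\begin{proof}
The map $S\to\mathbf B$ lands in the open set where all arrows are injective. The quotient stack of this open set by $\mathbf G$ is $(\Fl\times\Fl')/\GL(W)$. So the surjection of Theorem~\ref{main} factors through the convolution algebra of the varieties of triples $(F,F',K)$ over $\Fl\times\Fl'$.

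Starting from $F$, we can construct $K$ in order of decreasing $b$ and then increasing $a$, at each stage choosing a subspace
\[
K_{(a-1,b)}\subseteq K_{(a,b)}\subseteq K_{(a,b+1)} .
\]
Each choice changes one term of a partial flag in $W$, and the final flag is $F'$. These varieties are therefore generalised Bott--Samelson varieties for $\GL_N$. The result follows from Lemmas~\ref{subquotient} and~\ref{brauer}.
\end{proof}

\subsection{Affine symmetric groups}
We use Lusztig's relation between cyclic quivers and lattice chains \cite[\S11]{Lu}.

\begin{thm}\label{affine}
The non-equivariant convolution algebra of any finite family of Bott--Samelson varieties over the affine flag variety of $\mathrm{SL}_r$ is a subquotient of some $R_\beta(\Gamma_{r+1})$. Consequently Theorem C holds.
\end{thm}

\begin{proof}
Put $e=r+1$. We consider chains of lattices $L_a\subseteq L_{a+1}$ in $\CC((\varpi))^r$ with $L_{a+e}=\varpi^{-1}L_a$. Suppose that, in each period, one inclusion is an equality and the others have colength one. Forgetting the repetition then gives a point of the affine flag variety. If $L_{a+1}=L_{a+2}$, we may perform either of the following moves, extended periodically.
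\begin{itemize}[leftmargin=2.2em]
\item[$(i)$] Shrink $L_{a+1}$ by one dimension. It must become $L_a$. This moves the repetition down by one place and does not change the point of the flag variety.
\item[$(ii)$] Shrink $L_a$ by one dimension, so that it becomes $L_{a-1}$, and then shrink $L_{a+1}$ by one dimension. This moves the repetition down by two places. It replaces the old $L_a$ by an arbitrary lattice strictly between $L_{a-1}$ and $L_{a+2}$.
\end{itemize}
By moves $(i)$ we can arrange for move $(ii)$ to change any chosen lattice of the flag. Thus each Bott--Samelson variety is the variety of sequences of chains $L=L^0\supset L^1\supset\dots\supset L^n$, where $L$ is fixed and each $L^{k-1}/L^k$ is a prescribed one-dimensional representation of $\Gamma_e$. Move $(ii)$ removes the same dimension vector as two moves $(i)$. After appending moves $(i)$, we may therefore assume that $L/L^n$ has the same dimension vector $\beta$ for every member of our family.

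Let $\mathcal N\subset B$ be the set of nilpotent representations. It contains the image of $Z_\bb$ for every complete $\bb$. The chain $L$ is a projective module for the completed path algebra of $\Gamma_e$, so the homomorphisms $L\to(M,\alpha)$ form a vector bundle over $\mathcal N$. Let $\mathcal U$ be the open set of surjections in this bundle. The group $G$ acts freely on $\mathcal U$, and $\mathcal U/G$ is the space of subchains $L'\subset L$ with quotient of dimension $\beta$. This is a closed subset of the affine flag variety. Our Bott--Samelson varieties are $(Z_\bb\times_{\mathcal N}\mathcal U)/G$ for suitable complete $\bb$.

Pulling back along $\mathcal U\to\mathcal N$ gives a graded homomorphism from a truncation of $R_\beta(\Gamma_e)$ to our convolution algebra. On homology it is the pullback isomorphism for a vector bundle, followed by restriction to an open set. A fibre product of two Bott--Samelson varieties over the flag variety is paved by affine spaces, because the Schubert cells and the fibres are. Its homology is therefore spanned by classes of closed subvarieties. Each of these lifts to a $G$-stable subvariety of the open set, and extends to the vector bundle by taking its closure. So the homomorphism is surjective.

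For Theorem C, take a reduced expression for each element of $J$. Then $\mathcal E_y$ is a summand for every $y\in J$, in every characteristic. Now apply Lemma~\ref{brauer}, Lemma~\ref{subquotient} and Theorem~\ref{finite}.
\end{proof}

\begin{rmk}
By \cite{BCH}, the regular graded decomposition numbers of the algebras $A_h(n,\theta,\kappa)$ of \cite{BC} are parabolic $p$-Kazhdan--Lusztig polynomials of affine type $A$. Theorem C therefore applies to the corresponding adjustment numbers. In all our results the rank of the finite Weyl group, and the level of $\kappa'$, grow with the size of the affine problem. We make no claim about a fixed level.
\end{rmk}

\section{The construction for symmetric groups}\label{sec:eg}

Let $e=1$. In the coordinates of $\ZZ^2$ we have
\[
\|(a,b)\|=\max(a,b,0)-\min(a,b,0).
\]
So $\Lambda_0$ is the origin and the lanes are the concentric hexagons of the triangular lattice. The first lane has six vertices and six arrows. One arrow acts on $\Omega(\alpha)$ by the matrix $\alpha\in\mathfrak{gl}_n$, and the other five act by the identity.

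\begin{proof}[Proof of Theorem A]
For $d\in\Lambda_1$ we have $\|d+k\eps_z\|\geq k-1$. The targets of the arrows of $\Lambda_1$ are $(1,1)$, $(-1,0)$ and $(0,-1)$, and for these $\|d'-k\eps_z\|\geq k$. We may therefore take $m=n+1$ in Definition~\ref{framing}. Then
\[
\dim W=n\bigl(6(n+2)+6(n+1)+1\bigr)=12n^2+19n,
\]
and the result follows from Theorem~\ref{finite}.
\end{proof}

\begin{eg}
Let $n=2$. With the origin at the centre and dots for zeros, the spaces $V(1,1)$ and $V(2,0)$ have dimensions
\[
\begin{matrix}
\cdot&\cdot&1&1&1\\
\cdot&1&2&2&1\\
1&2&\cdot&2&1\\
1&2&2&1&\cdot\\
1&1&1&\cdot&\cdot
\end{matrix}
\qquad\qquad\text{and}\qquad\qquad
\begin{matrix}
\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&\cdot&2&2&\cdot\\
\cdot&2&\cdot&2&\cdot\\
\cdot&2&2&\cdot&\cdot\\
\cdot&\cdot&\cdot&\cdot&\cdot
\end{matrix}
\]
The module $\Omega(\alpha)$ has a unique quotient of the second dimension. A quotient of the first dimension is given by a line in $\CC^2$ which returns to itself round the second hexagon, that is, by an eigenline of $\alpha$. The two critical loci are thus $\mathfrak{gl}_2$ and its Grothendieck--Springer cover of degree two.

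The nested variety $C$ and its transpose compose to an endomorphism of degree zero of the complex attached to $V(2,0)$. By Proposition~\ref{merge}, its image under $\Psi$ is $\pm2$. In this way the coincidence of the trivial and sign representations in characteristic two is seen on a finite flag variety.
\end{eg}

\begin{rmk}
The varieties and the homomorphism in Theorem~\ref{main} are explicit, but we have not given a combinatorial rule for the permutations $x(\lambda)$ and $y_p(\mu)$. Nor do we know whether Theorem B holds for quivers with a branch point. Our construction uses the fact that the product of a circle and an interval embeds in the plane.
\end{rmk}

\end{document}
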